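# Online edge coloring in random order

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edges of a graph with $n$ vertices and maximum degree $\Delta$ arrive in a uniformly random order, and each must be properly colored on arrival. Bhattacharya, Grandoni and Wajc (2021) showed that $(1+o(1))\Delta$ colors suffice when $\Delta\gg\log n$. For large degrees, the best known bound on the number of colors beyond $\Delta$ was $\Delta^{3/4+o(1)}$, due to Blikstad, Svensson, Vintan and Wajc (2024).

We prove that the correct exponent is $1/3$. When the number of edges is known, $\Delta+O(\Delta^{1/3}\log^3 n)$ colors suffice with high probability, and $\Delta+o(\Delta^{1/3})$ colors do not. The upper bound builds a self-correcting drift into the algorithm and follows it with a system of martingales that sum errors over walks. The lower bound shows that a better algorithm would have to predict the final degrees before the input reveals them.

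## 1. Introduction

Let $G$ be an unknown simple graph with $n$ vertices, $m$ edges and maximum degree at most $\Delta$. An algorithm is given $n$, $m$ and $\Delta$, and then receives the edges in a uniformly random order. It must color each edge at once and permanently, giving different colors to edges that share a vertex. If $G$ were known, $\Delta+1$ colors would suffice by Vizing's theorem. We ask how many more are needed online.

Bar-Noy, Motwani and Naor [4] introduced online edge coloring in 1992, for adversarial orders. They conjectured that $(1+o(1))\Delta$ colors suffice when $\Delta\gg\log n$. The first progress was for random orders. Aggarwal, Motwani, Shah and Zhu [1] treated very dense multigraphs, and Bahmani, Mehta and Motwani [3] reached $1.26\Delta$ colors. Bhattacharya, Grandoni and Wajc [5] proved the random-order conjecture (see also [12, 15]). They also showed that $2\Delta-1$ colors are needed for some $\Delta=O(\log n)$.

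Blikstad, Svensson, Vintan and Wajc [6] proved the conjecture for all orders, using
$$\Delta+O\big(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n\big)$$
colors, and later obtained a deterministic $(1+o(1))\Delta$-coloring [7]. To our knowledge, $3/4$ was also the best exponent for random orders, and no lower bound growing as a power of $\Delta$ was known in that model for large degrees.

**Theorem 1.** *In the random-order model the following hold.*

*(i) There is a randomized online algorithm that, for every $G$, with high probability colors $G$ with $\Delta+O(\Delta^{1/3}\log^3n)$ colors.*

*(ii) Let $\Delta\to\infty$. For every randomized online algorithm with $\Delta+o(\Delta^{1/3})$ colors, there is a bipartite graph with maximum degree $\Delta$ and at most $4\Delta^3$ vertices on which it fails with probability $1-o(1)$.*

Thus the optimal number of colors is $\Delta+\Delta^{1/3+o(1)}$ whenever $(\log n)^{\omega(1)}\le\Delta\le(n/4)^{1/3}$. We do not determine the logarithmic factor.

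### 1.1. Methods

Fix one color. Following [6], each vertex $v$ keeps a number $F_v$, which plays the role of the probability that the color is still free at $v$. The indicator of being free, divided by $F_v$, is a martingale. If $F_v$ can be brought down to about $\eta$ at every vertex of degree $\Delta$, then such a vertex wastes about $\eta\Delta$ colors. However, $F_v$ picks up fluctuations of order $\Delta^{-1/2}$ early on, and these remain as $F_v$ decreases.

Bohman, Frieze and Lubetzky [8] met a barrier of this kind in random triangle removal. They passed it by exploiting a drift that pulls variables back to their trajectories, and by tracking a large family of aggregated variables, so that individual errors never have to be added in the worst case. We use both ideas, with a drift that we create ourselves. An edge is made more likely to get the color when its endpoints are behind schedule, and less likely when they are ahead. This rule resembles the self-balancing walk of [2].

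Since an edge acts on both endpoints, the drift is governed by a signless Laplacian $L$. It barely corrects an error that has opposite signs on the two sides of a nearly bipartite piece of $G$. But such errors are also created slowly, because coloring an edge of the piece removes a free vertex from each side. Roughly, a direction with eigenvalue $\lambda$ receives an error $\sqrt{\lambda/\Delta}$, and a correction of strength $s$ multiplies it by $e^{-s\lambda}$. At most $1/\sqrt{s\Delta}$ is left. To prove this at every vertex while $L$ itself changes, we track $e^{-sL}\xi$ for all relevant $s$, where $\xi$ is the error vector. These alternating sums over walks take the place of the ladder counts of [8].

If the correction starts when about $\tau\Delta$ edges remain at each vertex, it has strength $s=\tau/\eta$, so we need $\eta\tau\gtrsim1/\Delta$. At that moment the final degrees are known only to within $\sqrt{\tau\Delta}$, which must not exceed $\eta\Delta$. The two constraints meet at $\tau=\Delta^{-1/3}$ and $\eta=\Delta^{-2/3}$. The lower bound shows that every algorithm faces the same conflict.

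### 1.2. Comparison with adversarial order

For adversarial orders, $\Delta+\Omega(\sqrt\Delta)$ colors are necessary [9, 10]. Theorem 1 therefore separates the additive terms of the two models by a power of $\Delta$.

Random order helps in two ways. The late edges are a sample of the graph that produced the early errors, so they can undo those errors. Also, the final degrees can be estimated shortly before the end. Our main procedure leaves an uncolored graph of degree about $\Delta^{2/3}$ whose order is no longer random. For that graph a square-root loss is affordable, and §5 supplies an auxiliary algorithm with such a loss.

Throughout, $\ell=\log n$, and $C$ denotes absolute constants. An event holds *with very high probability* (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$.

## 2. Upper bound on the number of colors modulo single-color estimates

Let $\ell^{11}\le\Delta\le n$, and put
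$$\tau=\Delta^{-1/3},\qquad \eta=\ell^3\tau^2=o(\tau).$$
We first treat a *nearly regular* graph. By this we mean a graph on at most $n^3$ vertices in which each $v$ has degree $(1-h_v)\Delta$, where $0\le h_v\le\ell\tau$. The algorithm does not know the $h_v$. The edges arrive at independent uniform times in $[0,1]$.

Set $\mu=\tau\log(1/\eta)-\eta\in[0,\ell\tau]$, and define the trajectory $f=f(t)$ by
$$(1+\mu)t=1-f+\tau\log(1/f).$$
Then $f(0)=1$, $f(1)=\eta$, and
$$\nu:=-f'=(1+\mu)\frac f{f+\tau}.$$
Define $t_1$ by $f(t_1)=\tau$, so that $1-t_1\le\ell\tau$.

At time $t_1$ we estimate the degrees. Let $N_v$ be the number of edges at $v$ that have arrived, plus an independent variable with density $\frac\tau2e^{-\tau|x|}$. Put $\hat h_v=1-N_v/(t_1\Delta)$. The number of later edges at $v$ is binomial with mean at most $\ell/\tau^2$. Hence w.v.h.p.
$$|\hat h_v-h_v|\le\ell^2\tau^2\quad\text{for all }v.\tag{2.1}$$

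**The process for one color.** Initially every vertex is *free* and has $F_v=1$. Write $X_v=1/F_v$ if $v$ is free, and $X_v=0$ otherwise. Let $E_v=0$ before time $t_1$, and from then on let
$$E_v=F_v-\hat h_v-\big(F_v(t_1)-\hat h_v\big)f/\tau.\tag{2.2}$$
Each arriving edge is *shown* to the color independently with probability $1/2$. A shown edge $uv$ is ignored unless $F_u,F_v\ge f/2$ and $|E_u|,|E_v|\le\eta/4$. If it is not ignored, set
$$y=\frac{2\nu}\Delta\Big(1+\frac{E_u+E_v}\eta\Big),\qquad p=yX_uX_v.$$
Decrease $F_u$ by $yX_v$ and $F_v$ by $yX_u$, using the old values of $X$. These updates also apply to vertices that are not free. With probability $p$ the color *claims* $uv$, and then $u$ and $v$ cease to be free.

We always have $p\le C/(\Delta\eta\tau)<1/2$, and the claimed edges form a matching. If $u$ is free then $F_u$ is multiplied by $1-p$. Therefore $X_u$ and $X_v$ are both multiplied by
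$$\frac{\mathbf 1\{uv\text{ is not claimed}\}}{1-p}.\tag{2.3}$$

The following estimate is proved in §§3–4.

**Theorem 2.1.** *W.v.h.p., $(h_v+\eta)/2\le F_v(1)\le h_v+2\eta$ for every $v$.*

Unclaimed edges are handled by the next result, proved in §5.

**Theorem 2.2.** *Given $D\le n$, there is a randomized online algorithm with $D+O(\ell\sqrt D)$ colors that succeeds with high probability on every $n$-vertex graph of maximum degree at most $D$, in every fixed order.*

We also use the Chernoff bound under a condition on products, as in [16].

**Lemma 2.3.** *Suppose $W_1,\dots,W_K\in[0,b]$ satisfy $\mathbb E\prod_{c\in S}W_c\le a^{|S|}$ for all $S\subseteq[K]$. Then for $x>0$,*
$$\mathbb P\Big(\sum_cW_c\ge Ka+x\Big)\le\exp\Big(-\frac{x^2}{2b(Ka+x)}\Big).$$

*Proof.* For $\lambda>0$ we have $e^{\lambda W_c}\le1+(e^{\lambda b}-1)W_c/b$. Expanding the product bounds the moment generating function of the sum by that of $b$ times a Poisson variable with mean $Ka/b$. The usual tail bound follows. ∎

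Run the process for $K=\lfloor\Delta/(1+\mu)\rfloor$ colors at once, with independent showings and common estimates $\hat h_v$. Let $p_c$ be the probability with which color $c$ is to claim the current edge. If $\sum_cp_c\le1$, make the claims mutually exclusive, as in [7]. Otherwise make them independent. In either case, each color on its own follows exactly the process above.

**Lemma 2.4.** *W.v.h.p. no edge is claimed twice, and every vertex meets at most $\Delta-K+3\eta\Delta$ unclaimed edges.*

*Proof.* Condition on the arrival times and on $\hat h$. Let $S$ be a set of colors. By (2.3) and the inequality $1-\sum_{c\in S}p_c\le\prod_{c\in S}(1-p_c)$, the product $\prod_{c\in S}X_{v,c}$ is a supermartingale. So is $\prod_{c\in S}X_{u,c}X_{v,c}$ until $uv$ arrives, since no other edge contains both $u$ and $v$.

When $uv$ arrives, let $W_c=(2\nu/\Delta)X_{u,c}X_{v,c}$ if it is shown to $c$ and not ignored. Otherwise let $W_c=0$. Lemma 2.3 applies with $a=\nu/\Delta$ and $b=8\nu/(\Delta f^2)$, and $Ka\le f/(f+\tau)$.

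Before $t_1$ we have $p_c=W_c$. Taking $x=\tau/(f+\tau)$ shows that $\sum_cp_c>1$ has probability at most $\exp(-\tau^2\Delta/C)$. After $t_1$ we have $p_c\le\frac32W_c$, $Ka\le\frac12$ and $b\le C\ell^{-3}$. Taking $x=1/6$ gives the bound $\exp(-\ell^3/C)$. This proves the first assertion.

Next fix $v$ and put $b=2/(h_v+\eta)$. Apply Lemma 2.3 to $\min\{X_{v,c}(1),b\}$, with $a=1$ and $x=\ell\sqrt{bK}\le K$. Together with Theorem 2.1, this shows that w.v.h.p. the number of colors left free at $v$ is at most
$$(h_v+2\eta)(K+x)\le h_v\Delta+2\eta\Delta+C\ell^{3/2}\Delta^{1/3}\le h_v\Delta+3\eta\Delta.$$
Each other color has claimed an edge at $v$, and $v$ has degree $(1-h_v)\Delta$. The second assertion follows. ∎

*Proof of Theorem 1(i).* We may assume $\Delta\le n$. If $\Delta\le\ell^{12}$, Theorem 2.2 suffices. Otherwise, sample $m$ uniform points of $[0,1]$ and assign them, in increasing order, to the arriving edges. The edges now have independent uniform times. We make the graph nearly regular by estimating degrees and adding dummy edges, an idea used in [5].

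Put $\rho=\Delta^{-1/3}$ and $g=\ell^{2/3}\Delta^{1/3}$. Set aside the edges arriving before time $\rho$. If $v$ has degree $d_v$ and meets $k_v$ of these edges, then w.v.h.p. $|k_v-\rho d_v|\le g$ for all $v$. The remaining degree of $v$ is then at most $\Delta'=\lfloor(1-\rho)\Delta+g\rfloor$. More precisely, it lies in $[u_v-2g/\rho,\,u_v]$, where
$$u_v=\min\{\Delta',\ ((1-\rho)k_v+g)/\rho\}.$$

For each $v$, take a new clique on $\Delta'+1$ vertices, delete a matching of size $\lfloor(\Delta'-u_v)/2\rfloor$, and join the endpoints of that matching to $v$. Give the new edges independent uniform times in $[\rho,1]$. Conditionally on the edges set aside, and after rescaling time, we have a nearly regular input with parameter $\Delta'$. Color it as in Lemma 2.4.

Pass the edges set aside and the unclaimed real edges, as they arrive, to the algorithm of Theorem 2.2, with new colors and independent randomness. W.v.h.p. they form a graph of maximum degree at most
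$$D=\rho\Delta+g+\Delta'-K+3\ell^3\Delta^{1/3}=O(\ell\Delta^{2/3}).$$
The total number of colors is $K+D+O(\ell\sqrt D)=\Delta+O(\ell^3\Delta^{1/3})$. ∎

## 3. From single vertices to sums over walks

Fix one color. Let $\mathcal F_t$ record the edges shown to it by time $t$, their arrival times and its claims. For $t\ge t_1$, it also records the numbers $N_v$. It does not record the edges that arrived without being shown. From this point of view, about half of the graph or more may still arrive, even near the end.

Put $Y_e=2/(2-t)$ if $e$ has not yet been shown, and $Y_e=0$ otherwise. The noise in $N_v$, borrowed from differential privacy [13], gives the following.

**Lemma 3.1.** *With respect to $(\mathcal F_t)$, the edge $e$ is shown at rate $(1+\kappa_e)Y_e/2$, where $\kappa_e=0$ before $t_1$ and $|\kappa_e|\le3\tau$ afterwards.*

*Proof.* Without the numbers $N_v$, an edge not yet shown has rate $(1/2)/(1-t/2)=Y_e/2$. For $t\ge t_1$, condition also on the times and showings of all other edges. Changing the time of $e$ changes two counts by at most one, so it changes the density of $(N_v)$ by a factor of at most $e^{2\tau}$. As long as $e$ has not been shown, the law of the claims given $(N_v)$ is unaffected. By Bayes' formula, the rate is within a factor $e^{\pm2\tau}$ of $Y_e/2$. Averaging removes the extra conditioning. ∎

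Let $B$ be the symmetric matrix with entries $B_{uv}=Y_{uv}/\Delta$ on edges and zero elsewhere. Define
$$A=B\operatorname{diag}(X),\qquad L=I+A,\qquad \xi=F-h-fA\mathbf 1.$$
The vector $\xi$ starts at zero, and we freeze it at time $t_1$. We write $\|\cdot\|$ for the maximum norm and its operator norm. Put
$$d=f\Delta,\qquad\alpha=\frac\ell{\sqrt d},\qquad\sigma=\frac{\ell^{5/4}}{\sqrt\Delta},\qquad\bar s=\frac{\min\{f,\tau\}}\eta.$$
These satisfy
$$\bar s\ge1,\qquad\bar s\alpha\le\ell^{-2},\qquad\bar s/d\le1/(\eta\Delta)=o(1).\tag{3.1}$$

Let $T$ be the infimum of the times at which one of the following fails:
$$\|A\mathbf 1-\mathbf 1+h\|\le\alpha,\tag{3.2}$$
$$\|e^{-sL}\xi\|\le\sigma/\sqrt{1+s}\quad\text{for all integers }0\le s\le\bar s,\tag{3.3}$$
$$\|E\|\le\eta/4.\tag{3.4}$$
We also stop at $t_1$ if (2.1) fails. All processes below are stopped at $T$. A jump at $T$ is included, and it is governed by a state satisfying these bounds.

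Before $T$, the definition of $\xi$, (2.2) and the bound $\sigma=o(\tau)$ give
$$F_v=h_v+(1+o(1))f+E_v,\qquad\text{and}\qquad|F_v-f|\le2\ell\tau\ \text{ if }t\le t_1.\tag{3.5}$$
In particular, no shown edge is ignored, $X_v\le2/f$, and the entries of $A$ are at most $4/d$. By (3.5), Theorem 2.1 follows if w.v.h.p. we never stop.

### 3.1. Changes in the operator

Write $\delta$ for the jump of a process when an edge is shown, and put $L^+=L+\delta A$. For a quantity $J$ attached to jumps, let $\mathcal R[J]$ be the sum over edges $e$ of the rate of $e$ times the expected value of $J$ when $e$ is shown. The *drift* of a process $V$ is its derivative between jumps plus $\mathcal R[\delta V]$. Its *variance rate* is $\mathcal R[(\delta V)^2]$, and its *total variance* is the integral of this rate. Subtracting the integrated drift from $V$ leaves a martingale.

We use Freedman's inequality in continuous time [14, Lemma 2.1]. A martingale $M$ with $M_0=0$, jumps at most $b$ in absolute value and total variance at most $v$ satisfies
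$$\mathbb P(\sup|M|\ge x)\le2\exp\big(-x^2/(2v+2bx)\big).$$
Consequently,
$$b\ell=o(x)\ \text{ and }\ v\ell=o(x^2)\quad\Longrightarrow\quad\sup|M|=o(x)\ \text{ w.v.h.p.}\tag{3.6}$$

When $uv$ is shown, (2.3) gives $\delta X_u=\chi X_u$ and $\delta X_v=\chi X_v$, where
$$|\chi|\le1,\qquad\mathbb E\chi=0,\qquad\mathbb E\chi^2\le\mathbb E|\chi|=2p.$$
The rate of $uv$ times $p$ is at most $2\nu B_{uv}X_uX_v$.

**Lemma 3.2.** *Before $T$ the following hold.*

*(a) We have $\|\delta A\|\le C/d$, and $\mathcal R[|\delta A|]\le C(\nu/f)A$ entrywise. The drift of $A$ is zero before $t_1$ and has norm at most $C\tau$ afterwards.*

*(b) For $0\le s\le\bar s$ and all vertices $o,u$,*
$$\|e^{-sL}\|\le2,\qquad|(e^{-sL})_{ou}|\le e^{-s}\mathbf 1\{o=u\}+C/d.$$
*The same bounds hold for $L^+$.*

*Proof.* A jump changes at most two entries in each row, each by at most its own size. This bounds $\|\delta A\|$.

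Between jumps, $A_{zu}$ grows at relative rate $1/(2-t)$. It drops to zero at rate $(1+\kappa_{zu})/(2-t)$. The other edges at $u$ cause jumps of mean zero. This gives the statement on the drift. Moreover,
$$\mathcal R[|\delta A_{zu}|]\le A_{zu}\big(2+4\nu X_u(A\mathbf 1)_u\big)\le C(\nu/f)A_{zu},$$
because $\nu/f\ge1/2$.

For (b), we have $\|e^{-sL}\|\le e^{s(\|A\|-1)}\le2$ by (3.1) and (3.2). The bound on entries follows from
$$e^{-sL}=e^{-s}I-\int_0^se^{-q}e^{-(s-q)L}A\,dq.$$
The same proof works for $L^+$, since $\|A+\delta A\|\le1+\alpha+C/d$. ∎

Part (b) has two consequences. For $s\le\bar s$ and every vector $r$ supported on two vertices,
$$\sum_u(e^{-sL})_{ou}^2\le C(e^{-s}+1/d),\qquad\int_0^s\|e^{-qL^+}r\|\,dq\le C\|r\|.\tag{3.7}$$

### 3.2. The effect on sums over walks

The next lemma bounds the error made by treating $L$ as constant at each instant.

**Lemma 3.3.** *Fix a vertex $o$ and a time interval. Let $s=s(t)\in[0,\bar s]$ be smooth and deterministic on this interval. Let $z$ be an adapted vector process that is piecewise smooth and jumps only when an edge is shown. Suppose that before $T$, for a deterministic function $Z$ and every possible jump,*
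$$\int_0^s\|e^{-qL}z\|\,dq\le Z,\qquad\int_0^s\|e^{-qL^+}\delta z\|\,dq\le C\tau^2.$$
*Then, with $L$ on the right evaluated just before the current time,*
$$d(e^{-sL}z)_o=\big(e^{-sL}(dz-\dot sLz\,dt)\big)_o+dW+d\widetilde W.\tag{3.8}$$
*Here $\sup|\widetilde W|=O(\ell\tau^2)$ w.v.h.p. The jumps, variance rate and drift of $W$ are bounded in absolute value by*
$$\frac{CZ}d,\qquad\frac{C\nu}f\cdot\frac{Z^2}d,\qquad\frac{C\nu}f\cdot\frac{sZ}d+C\tau Z,\tag{3.9}$$
*respectively.*

*Proof.* Let $W$ collect the change of $L$ between jumps and the jumps $((e^{-sL^+}-e^{-sL})z)_o$. Let $\widetilde W$ collect the jumps $((e^{-sL^+}-e^{-sL})\delta z)_o$. Then (3.8) holds.

Applying Duhamel's formula twice gives $(e^{-sL^+}-e^{-sL})z=D_1+D_2$, where
$$D_1=-\int_0^se^{-(s-q)L}\,\delta A\,e^{-qL}z\,dq,$$
$$D_2=\int_0^s\!\!\int_0^{s-q}e^{-rL}\,\delta A\,e^{-(s-q-r)L^+}\,\delta A\,e^{-qL}z\,dr\,dq.$$
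By Lemma 3.2 and $s\le d$, both have norm at most $CZ/d$. Now apply the entrywise bound of Lemma 3.2(a) to the leftmost $\delta A$, and norm bounds to everything on its right. This gives
$$\mathcal R[|(D_1)_o|]\le C(\nu/f)Z,\qquad\mathcal R[|(D_2)_o|]\le C(\nu/f)sZ/d.$$
The first two bounds in (3.9) follow. Since $D_1$ is linear in $\delta A$, the sum of $\mathcal R[D_1]$ and the change between jumps is obtained by substituting the drift of $A$ for $\delta A$ in $D_1$. It has norm at most $C\tau Z$, which proves the third bound.

Finally,
$$(e^{-sL^+}-e^{-sL})\delta z=-\int_0^se^{-(s-q)L}\,\delta A\,e^{-qL^+}\delta z\,dq.$$
The vectors to the right of $\delta A$ depend on the jump, so we first dominate the factor on its left. For $0\le r\le s$, the matrix $e^{-rL}$ is dominated entrywise in absolute value by $H_r=e^{-r(I-A)}$, which has norm at most $2$.

In both applications below the second hypothesis is verified in a stronger, uniform form, and we read it that way: $\|e^{-qL^+}\delta z\|\le g(q)$ for every possible jump, where $g$ does not depend on the jump and $\int_0^sg\le C\tau^2$. Then
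$$|\delta\widetilde W|\le\int_0^s(H_{s-q}|\delta A|\mathbf 1)_o\,g(q)\,dq.$$
Hence $|\delta\widetilde W|\le C\tau^2/d$ and $\mathcal R[|\delta\widetilde W|]\le C(\nu/f)\tau^2$. Since $\int(\nu/f)\,dt\le\ell$, the integrated drift is $O(\ell\tau^2)$ and the total variance is $O(\ell\tau^4/(\eta\Delta))$. Now apply (3.6). ∎

We call the first term on the right of (3.8) the *main term*.

## 4. Tracking a single color

We show that w.v.h.p., at all times up to and including $T$, the left sides of (3.2)–(3.4) are $o(1)$ times their right sides. The processes are right-continuous, so together with (2.1) this rules out stopping and proves Theorem 2.1. We repeatedly use $\nu\,dt=-df$.

### 4.1. Weighted degrees

The variable $(A\mathbf 1)_v$ starts at $1-h_v$. While $f\ge f_0$, Lemma 3.2(a) bounds both its jumps and its total variance by $C/(f_0\Delta)$. Its integrated drift is zero before $t_1$. After $t_1$ it is $O(\ell\tau^2)$, whereas $\alpha\ge\ell\tau$. Applying (3.6) for each dyadic $f_0$ gives $\|A\mathbf 1-\mathbf 1+h\|=o(\alpha)$, as required.

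### 4.2. The accumulated error

Fix a vertex $o$ and an integer $0\le s\le\tau/\eta$. Put
$$x=\sigma/\sqrt{1+s}\ \ge\ \tfrac12\ell^{11/4}\tau^2.$$
We follow $(e^{-sL}\xi)_o$ for as long as $s\le\bar s$. During this time $d\ge(1+s)\eta\Delta/2$.

Before $t_1$, the drift of $F$ is $-\nu A\mathbf 1$ and the drift of $A$ is zero. Thus $\xi$ is a martingale. When $uv$ is shown before $t_1$,
$$\delta\xi=-fB\,\delta X+r,\tag{4.1}$$
where $r$ is supported on $\{u,v\}$ and $r_u=-yX_v+fA_{uv}(1+\chi)$, with the symmetric formula for $r_v$. So
$$|r_u|\le CX_v/\Delta\le C\tau^2,\qquad\|fB\,\delta X\|\le C/\Delta.$$
Lemma 3.2(b) now gives, for every jump,
$$\|e^{-qL^+}\delta\xi\|\le C/\Delta+C\tau^2(e^{-q}+1/d).$$
The integral of this bound over $[0,s]$ is $O(\tau^2)$. Also, (3.3) extends to real $s$ at the cost of a factor $3$, by Lemma 3.2(b). Hence Lemma 3.3 applies to $z=\xi$ with $Z=C(1+s)x$.

We have $\widetilde W=O(\ell\tau^2)=o(x)$. For $W$, use
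$$\int\frac\nu{fd}\,dt\le\frac2{(1+s)\eta\Delta},\qquad\frac{1+s}{\eta\Delta}\le2\ell^{-6},\qquad(1+s)\tau\le2\ell^{-3}.$$
By (3.9), $W$ has jumps $O(x/(\eta\Delta))$, total variance $O(\ell^{-6}x^2)$ and integrated drift $O(\ell^{-3}x)$. So $W=o(x)$ w.v.h.p.

The main term is a martingale with jumps $O(\tau^2)$, and it is constant after $t_1$. We bound its variance for the two parts of (4.1) separately. By (3.7), the part $r$ contributes a variance rate of at most
$$C\sum_u(e^{-sL})_{ou}^2\sum_v\frac{B_{uv}X_v^2}\Delta\le\frac C{(1+s)f\Delta}.$$
Since $\nu\ge1/2$ before $t_1$, this integrates to at most $C\ell/((1+s)\Delta)$.

For the other part, the power series shows that $e^{-sL}B$ is symmetric. Let $a$ be its column indexed by $o$. The jump is then $-f\chi(a_uX_u+a_vX_v)$, with variance rate at most
$$C\nu f^2\sum_{uv}B_{uv}X_uX_v(a_uX_u+a_vX_v)^2.\tag{4.2}$$
Only free vertices contribute.

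On the free vertices, $L$ is self-adjoint for the inner product $\langle a,b\rangle=\sum_uX_ua_ub_u$, and its spectrum lies in $[-\alpha,2+\alpha]$. The other columns of $A$ vanish. So the restriction of $a$ to the free vertices is $e^{-sL}$ applied to the restriction of column $o$ of $B$. That column has squared norm at most $2(A\mathbf 1)_o/\Delta\le4/\Delta$. The spectral theorem and $s\alpha\le1$ give $\langle a,a\rangle\le C/\Delta$ and
$$\sum_{uv}B_{uv}X_uX_v(a_u+a_v)^2\le\langle a,(L+\alpha I)a\rangle\le\frac C{(1+s)\Delta}.\tag{4.3}$$

For free $u$ and $v$, (3.5) gives $|X_u-X_v|\le C\ell\tau/f^2$. Therefore
$$(a_uX_u+a_vX_v)^2\le\frac C{f^2}(a_u+a_v)^2+\frac{C\ell^2\tau^2}{f^4}a_v^2.$$
Substituting this into (4.2) and integrating over $\tau\le f\le1$ gives at most
$$\frac C{(1+s)\Delta}+\frac{C\ell^2\tau}\Delta\le\frac C{(1+s)\Delta}.$$

The main term thus has total variance at most $C\ell/((1+s)\Delta)=C\ell^{-3/2}x^2$. By (3.6) it is $o(x)$ w.v.h.p. A union bound over $o$ and $s$ completes the treatment of (3.3).

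### 4.3. Self-correction

After $t_1$, the drift of $E_v$ is
$$\nu\,\frac{F_v(t_1)-\hat h_v}\tau-\nu\sum_uA_{vu}(1+\kappa_{uv})\Big(1+\frac{E_u+E_v}\eta\Big).$$
Substitute $F(t_1)=h+\tau A(t_1)\mathbf 1+\xi$. By (2.1), (3.2) and (3.4), the drift of the vector $E$ equals
$$\nu\Big(-\frac{LE}\eta+\frac\xi\tau+\mathcal E\Big),\qquad\text{where }\ \|\mathcal E\|\le C(\ell^2\tau+\alpha).\tag{4.4}$$

Fix a vertex $o$ and a multiple $f_0$ of $\eta$ in $[\eta,\tau]$. On the interval where $f_0\le f\le\tau$, let $s=(f-f_0)/\eta$. We follow $(e^{-sL}E)_o$, which starts at zero.

When $uv$ is shown, $\delta E$ is supported on $\{u,v\}$, and $|\delta E_u|\le C\nu X_v/\Delta\le C\tau^2$. So for every jump, $\|e^{-qL^+}\delta E\|\le C\tau^2(e^{-q}+1/d)$. Together with (3.4), this shows that Lemma 3.3 applies to $z=E$ with $Z=f$.

Again $\widetilde W=O(\ell\tau^2)=o(\eta)$. By (3.9), $W$ has jumps $O(1/\Delta)$, total variance $O(\tau/\Delta)=O(\tau^4)$ and integrated drift $O(\tau/(\eta\Delta)+\tau^2)=O(\tau^2)$. So $W=o(\eta)$ w.v.h.p.

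Since $\dot s=-\nu/\eta$, the first term of (4.4) cancels in the main term. By (3.3), the rest of the drift integrates to at most
$$C\int_{f_0}^\tau\Big(\frac\sigma{\tau\sqrt{1+s}}+\ell^2\tau+\frac\ell{\sqrt{f\Delta}}\Big)df\le C\sigma\sqrt{\eta/\tau}+C\ell^2\tau^2=O(\ell^{-1/4}\eta).$$
The jumps of the main term are $O(\tau^2)$. By (3.7), its variance rate is at most
$$C(e^{-s}+1/d)\frac{\nu^2}{f\Delta}\le C\nu\tau^2(e^{-s}+1/d).$$
This integrates to at most $C\tau^2(\eta+\ell/\Delta)=O(\ell^{-3}\eta^2)$. Hence (3.6) gives $\|e^{-sL}E\|=o(\eta)$ w.v.h.p., simultaneously for all $f_0$.

At any time after $t_1$, some choice of $f_0$ has $0\le s\le1$. For this choice $\|e^{sL}\|\le e^3$, so $\|E\|=o(\eta)$. This completes the proof of Theorem 2.1. ∎

## 5. Coloring the leftover edges

Here we prove Theorem 2.2. The notation of §§2–4 is no longer in force. As in [9], we reduce coloring to finding a matching that contains each edge with nearly the largest possible probability.

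**Lemma 5.1.** *For every real $D\ge2$ there is an online matching algorithm which, on any graph of maximum degree at most $D$ in any fixed order, matches each edge with probability at least $(1-\varepsilon(D))/D$, where $\varepsilon(D)=C\log D/\sqrt D$.*

The proof again uses the martingales of [6]. A vertex may retire without being matched, as in the marking algorithm of [10]. Its spending is limited by a buffer, a device similar to one in [11].

*Proof.* We may assume that $D$ is large. First suppose that $D$ is an integer and the graph is bipartite. Put
$$\delta=\frac4{\sqrt D},\qquad y=\frac1D\Big(1-\frac{6\log D}{\sqrt D}\Big),\qquad\psi(a,x)=x-a\delta\big(1-e^{-x/(a\delta)}\big).$$
Note that $0\le\psi(a,x)\le x^2/(2a\delta)$.

For an arriving edge $uv$, let $a_u=\delta+(D-k_u)y\in[\delta,1]$, where $k_u$ counts the earlier edges at $u$. Define $a_v$ likewise. By continuity we can choose $x\in[y,2y]$ with
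$$x-\psi(a_u,x)-\psi(a_v,x)=y.$$
These parameters depend only on the input.

Each vertex $u$ starts *active*, with $F_u=1$ and a buffer $R_u=\delta\log D$. Let $X_u=\mathbf 1\{u\text{ is active}\}/F_u$. When $uv$ arrives, draw independent signals $I_u,I_v\in\{0,1\}$ with means $a_uX_u$ and $a_vX_v$, and an independent uniform $U\in[0,1]$. Then $u$ does the following, and $v$ acts symmetrically.

1. It subtracts $W_u=\min\{R_u,I_vx/a_v\}$ from both $F_u$ and $R_u$.
2. It retires if $I_u=1$ and $U<W_u/a_u$.
3. It adds $\rho_u=-\delta\log\big(1-a_v+a_ve^{-x/(a_v\delta)}\big)$ to $R_u$.

The edge is matched if both endpoints retire at this step.

*The probabilities are valid.* We have $W_u/a_u\le2y/\delta^2<1$. Also,
$$\rho_u=-\delta\log\Big(1-\frac{y+\psi(a_u,x)}\delta\Big)\le y+\frac{6y^2}{a_u\delta}.$$
The sum of $y/a_u$ over the edges at $u$ is at most $\log(1/\delta)$, and the buffer is never negative. So after $k$ edges at $u$,
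$$F_u\ge1-\delta\log D-ky-\frac{6y}\delta\log\frac1\delta\ge\delta+(D-k)y.$$
Thus $F_u>0$ and $a_uX_u\le1$ throughout.

*The signals are independent after a change of measure.* Given the past and $I_v$, an active $u$ retires with probability $W_u/F_u$. So the update of $X_u$ preserves its mean, even conditionally on $I_v$.

Fix the edge $uv$. Let $uv_1,\dots,uv_k$ be the earlier edges at $u$, and let $I_j$ and $a_j$ be the signal and parameter of $v_j$ on $uv_j$. Let $Z_j$ equal $X_{v_j}$ before that edge and $I_j/a_j$ after it. The vertices $v,v_1,\dots,v_k$ are distinct and lie on one side of the bipartition. So for $S\subseteq[k]$, an edge avoiding $u$ changes at most one factor of $X_uX_v\prod_{j\in S}Z_j$. The edge $uv_j$ can change only $X_u$ and $Z_j$, and it preserves the mean of the product by the previous paragraph.

The product is therefore a martingale until $uv$ arrives. At that time,
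$$\mathbb E\Big[X_uX_v\prod_{j\in S}I_j\Big]=\prod_{j\in S}a_j.$$
Under the probability measure $\mathbb Q$ with density $X_uX_v$, the signals received by $u$ are thus independent, with means $a_j$. By symmetry the same holds for the signals received by $v$.

*The buffer is rarely short.* We claim that, under $\mathbb Q$, each successive value $R$ of the buffer of $u$ satisfies
$$\mathbb Q(R\le z)\le\lambda(1-e^{-z/\delta})\quad\text{for }z\ge0,\qquad\text{where }\lambda=\frac D{D-1}.$$
This holds initially. A step replaces $R$ by $(R-J)_++\rho$, where $J\ge0$ is independent of $R$ and $\mathbb E_{\mathbb Q}e^{-J/\delta}=e^{-\rho/\delta}$. For $z<\rho$ the new probability is zero. For $z\ge\rho$ it equals $\mathbb Q(R\le z-\rho+J)$, and averaging the old bound over $J$ proves the claim.

Integrating the claim gives $\mathbb E_{\mathbb Q}(x-a_vR_u)_+\le\lambda\psi(a_v,x)$. Given the past, $uv$ is matched with probability $X_uX_v\min\{x,a_vR_u,a_uR_v\}$. Its overall probability of being matched is therefore at least
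$$x-\lambda\psi(a_v,x)-\lambda\psi(a_u,x)=x-\lambda(x-y)\ge(2-\lambda)y.$$
This proves the bipartite case.

For a general graph, take a uniformly random bipartition and put $D'=\lceil D/2+\sqrt{D\log D}\rceil$. Pass a crossing edge to the bipartite algorithm with parameter $D'$ if each endpoint has met fewer than $D'$ crossing edges so far. By Hoeffding's inequality, each edge is passed on with probability at least $\frac12(1-2D^{-2})$. The lemma follows. ∎

*Proof of Theorem 2.2.* If $D\le\ell^2$, greedy coloring suffices. Otherwise we use a critical interval, as in [8]. Put
$$w=5\ell,\qquad D_0=D+w,\qquad\theta_j=2\big(\varepsilon(D_j)+w/D_j\big),\qquad D_{j+1}=D_j-1+\theta_j.$$
Let $J$ be the first index with $\theta_J>1/2$. Then $D_J=O(\ell)$. Until then the $D_j$ fall by at least $1/2$ per step, so
$$J\le D_0+\sum_{j<J}\theta_j\le D+O(\sqrt D\log D+w\log D)=D+O(\ell\sqrt D).$$

For $0\le j<J$, color $j$ runs Lemma 5.1 with parameter $D_j$ on the edges rejected by all earlier colors. These algorithms can run side by side. The input of each is independent of its own randomness.

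Fix $v$. Let $S_j$ be $D_j$ minus the degree of $v$ in the input of color $j$, and stop at the first $j$ for which this is negative at some vertex. We have $S_0\ge w$ and
$$S_{j+1}=S_j+\theta_j-\mathbf 1\{\text{color }j\text{ misses }v\}.$$
If $S_j\le w$, then color $j$ misses $v$ with conditional probability at most $\theta_j/2$. In that case the conditional mean of $e^{-S_{j+1}}$ is at most $e^{-S_j}$. If $S_j>w$, then $e^{-S_{j+1}}\le e^{1-w}$.

The stopped value of $e^{-S_J}$ therefore has mean at most $(J+1)e^{1-w}=o(1/n)$. By Markov's inequality and a union bound, with high probability no vertex causes a stop. The edges rejected by all $J$ colors then have maximum degree $O(\ell)$, and we color them greedily with $O(\ell)$ further colors. ∎

## 6. Lower bound on the number of colors

Suppose an algorithm has $\Delta+q$ colors, where $0\le q=o(\Delta^{1/3})$. In this section all asymptotics are as $\Delta\to\infty$. Choose an integer $s\ge\Delta^{1/4}$ with $q=o(s)$ and $s=o(\Delta^{1/3})$. Put $r=\lceil\sqrt{s\Delta}\rceil$, so that
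$$s^2=o(r),\qquad rs=o(\Delta).\tag{6.1}$$

Let $P=\Delta^3$. The side $W$ of our bipartite graph consists of $P$ pairs of vertices. In each pair, a fair coin decides which vertex is *full*, with degree $\Delta$. The other is *short*, with degree $\Delta-s$. The side $U$ consists of $\Delta^2(2\Delta-s)$ vertices of degree $\Delta$. Choose a uniformly random simple bipartite graph with these degrees, and present it in random order.

The number of edges, $m=\Delta|U|$, is fixed. Call the last $r|U|$ edges *late* and the others *early*. Put $\beta=s/(2\Delta)$, so that
$$|W|-|U|=\beta|W|=Ps/\Delta.$$
At any moment, call a color *scarce* if it is free at no more than $\beta|U|$ vertices of $U$. A scarce color is free at no more than $3\beta|U|$ vertices of $W$.

**Lemma 6.1.** *With high probability, only $o(Ps)$ late edges receive a color that is scarce when they arrive.*

*Proof.* Condition on the coins of the pairs, the randomness of the algorithm and the edges so far. Suppose that $M\ge|U|\log^2\Delta$ edges remain, of which $r_v$ meet $v$. The remaining graph is uniform among the possible completions.

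Take a completion containing a given $uv$. Choose a remaining edge $u'v'$ such that neither $uv'$ nor $u'v$ is in the whole graph, and replace $uv,u'v'$ by $uv',u'v$. There are at least $M-2\Delta^2\ge M/2$ choices. Each resulting completion arises in at most $r_ur_v$ ways. Hence the next edge is $uv$ with probability at most $2r_ur_v/M^2$.

By hypergeometric tail bounds, with high probability $r_v\le2M/|U|$ for all $v$ and all such $M$. At a step where these bounds hold, the next edge receives a scarce color with probability at most
$$2\Delta\cdot3\beta^2|U|^2\cdot\frac8{|U|^2}=O(s^2/\Delta).$$
Summing over late steps gives $O(Prs^2/\Delta)$, which is $o(Ps)$ by (6.1). The last $|U|\log^2\Delta$ edges also number $o(Ps)$. Markov's inequality completes the proof. ∎

**Lemma 6.2.** *Any rule that guesses the short vertex of each pair from the early edges and independent randomness is, with high probability, wrong on at least $P/3$ pairs.*

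*Proof.* Reveal the early edges. For each late edge, also reveal its endpoint in $U$ and the pair containing its other endpoint. All outcomes of the coins admit equally many graphs. So, given this information, the pairs are independent, and each is uniform over the admissible ways of dividing its late edges between its two vertices.

The two vertices of a given pair have a common neighbor with probability at most $\Delta^2/P=o(1)$, by symmetry among the short vertices. Suppose they have none. Let $j$ and $j'$ be the numbers of late edges at the full and the short vertex. The true outcome of the coin admits $\binom{j+j'}j$ divisions, and the opposite outcome admits $\binom{j+j'}{j-s}$. The ratio of these numbers is
$$\prod_{i=0}^{s-1}\frac{j-i}{j'+1+i}.$$

Both $j$ and $j'$ have mean $r+o(1)$ and variance at most $r$. By (6.1) and Chebyshev's inequality, with probability $1-o(1)$ both equal $r+o(r/s)$. The ratio is then $1+o(1)$.

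So with high probability, all but $o(P)$ of the coins remain fair up to $o(1)$ given the revealed information. They are conditionally independent, and the lemma follows. ∎

*Proof of Theorem 1(ii).* Suppose that the algorithm colors every edge and that the conclusion of Lemma 6.1 holds. Call a color *closed* if it is scarce just after the last early edge.

At the end, each vertex of $U$ misses exactly $q$ colors. A color that is not closed ends up free at no fewer than $\beta|U|-1$ vertices of $U$, less the number of times it is used while scarce. The number of such colors is therefore at most
$$\frac{q|U|+o(Ps)}{\beta|U|-1}=o(\Delta).$$

For $v\in W$, let $z_v$ count the closed colors free at $v$ just after the last early edge. Let $z'_v$ count those still free at the end. Lemma 6.1 gives $\sum_v(z_v-z'_v)=o(Ps)$. Every color misses at least $|W|-|U|=Ps/\Delta$ vertices of $W$, so
$$\sum_vz'_v\ge(1-o(1))Ps.$$
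On the other hand, $z'_v\le q+s\mathbf 1\{v\text{ is short}\}$, and these upper bounds sum to $(1+o(1))Ps$. It follows that
$$\sum_{v\in W}\big|z_v-s\mathbf 1\{v\text{ is short}\}\big|=o(Ps).$$

Thus, in all but $o(P)$ pairs, the vertex with the larger $z_v$ is the short one. But the numbers $z_v$ are determined by the early edges and the randomness of the algorithm. By Lemma 6.2 this event has probability $o(1)$.

The algorithm therefore succeeds with probability $o(1)$ on our random graph, and hence on some fixed graph in its support. That graph has at most $4\Delta^3$ vertices. ∎

## References

[1] G. Aggarwal, R. Motwani, D. Shah and A. Zhu, *Switch scheduling via randomized edge coloring*, FOCS 2003.

[2] R. Alweiss, Y. P. Liu and M. Sawhney, *Discrepancy minimization via a self-balancing walk*, STOC 2021.

[3] B. Bahmani, A. Mehta and R. Motwani, *Online graph edge-coloring in the random-order arrival model*, Theory Comput. 8 (2012), 567–595.

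[4] A. Bar-Noy, R. Motwani and J. Naor, *The greedy algorithm is optimal for on-line edge coloring*, Inform. Process. Lett. 44 (1992), 251–253.

[5] S. Bhattacharya, F. Grandoni and D. Wajc, *Online edge coloring algorithms via the nibble method*, SODA 2021.

[6] J. Blikstad, O. Svensson, R. Vintan and D. Wajc, *Online edge coloring is (nearly) as easy as offline*, STOC 2024.

[7] J. Blikstad, O. Svensson, R. Vintan and D. Wajc, *Online edge coloring: sharp thresholds*, arXiv:2507.21560.

[8] T. Bohman, A. Frieze and E. Lubetzky, *Random triangle removal*, Adv. Math. 280 (2015), 379–438.

[9] I. R. Cohen, B. Peng and D. Wajc, *Tight bounds for online edge coloring*, FOCS 2019.

[10] I. R. Cohen and D. Wajc, *Randomized online matching in regular graphs*, SODA 2018.

[11] A. Dinev and S. M. Weinberg, *Simple and optimal online contention resolution schemes for $k$-uniform matroids*, ITCS 2024.

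[12] A. Dudeja, R. Goswami and M. Saks, *Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs*, SODA 2025.

[13] C. Dwork, F. McSherry, K. Nissim and A. Smith, *Calibrating noise to sensitivity in private data analysis*, TCC 2006.

[14] S. van de Geer, *Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes*, Ann. Statist. 23 (1995), 1779–1801.

[15] J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney and J. Tarnawski, *Online edge coloring via tree recurrences and correlation decay*, STOC 2022.

[16] A. Panconesi and A. Srinivasan, *Randomized distributed edge coloring via an extension of the Chernoff–Hoeffding bounds*, SIAM J. Comput. 26 (1997), 350–368.
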